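\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HK}{\mathbb H_K}
\newcommand{\PK}{\mathbb P^{1,\mathrm{an}}_K}
\newcommand{\JR}{\mathcal J_R}
\newcommand{\FR}{\mathcal F_R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
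\newcommand{\cT}{\mathcal T}
\newcommand{\go}{\mathfrak o}
\newcommand{\e}{\varepsilon}
\newcommand{\dH}{d_{\mathbb H}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\CritI}{Crit^{I}}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Wandering Fatou Components of Rational Maps]{Wandering Fatou Components of Tame and Wild Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a complete and algebraically closed non-Archimedean field in which the elements algebraic over some discretely valued subfield are dense. We describe the nonclassical Julia points of an arbitrary tame rational map over $K$, and we prove that each of its wandering Fatou components lies in the basin of a periodic orbit. This extends Trucco's theorem from polynomials to rational maps. We then show that tameness cannot be dropped even for algebraic coefficients: for every prime $p$ there is a polynomial with coefficients in $\Q_p$ having a wandering Fatou component which is not attracted to a periodic orbit. This disproves the $p$-adic no wandering domains conjecture.
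\end{abstract}

\maketitle

\section{Introduction}

This paper is about the iteration of a rational map $R\in K(z)$ of degree $d\ge2$, where $K$ is an algebraically closed field, complete for a nontrivial non-Archimedean absolute value. We say that $K$ is \emph{of discrete type} if it has a discretely valued subfield $k$ such that the elements algebraic over $k$ are dense in $K$. The examples to keep in mind are $\C_p$ and the completed field of Puiseux series over $\C$. The map $R$ acts on the Berkovich projective line $\PK$. We write $\JR$ for its Julia set and $\HK=\PK\setminus\mathbb P^1(K)$ for the hyperbolic space.

A complex rational map has no wandering Fatou component, by Sullivan's theorem~\cite{sullivan}. Over $K$ the residue classes at a periodic point of type II may wander, but then they converge to the periodic orbit~\cite{ben05}. The real question is whether there are wandering components outside the basins of periodic orbits. Benedetto~\cite{ben02} found such components for polynomials over $\C_p$. His construction uses wild ramification, so one expects a positive result for \emph{tame} maps (Definition~\ref{def:tame}). Every rational map is tame when the residual characteristic is zero or larger than $d$.

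Three cases have been settled. Benedetto~\cite[Theorem B]{ben05} treated maps with coefficients in a discretely valued field of residual characteristic zero, and asked in question (2) of that paper about coefficients in an algebraically closed field. Trucco~\cite[Theorem A]{trucco} proved that for a tame polynomial over a field of discrete type, the nonclassical Julia points form finitely many grand orbits of cycles, and he deduced the nonwandering statement. Kiwi~\cite{kiwi} treated quadratic rational maps over the Puiseux series, and conjectured an extension to rational maps over fields of discrete type.

For rational maps one cannot expect finitely many grand orbits, since the Julia set of a Latt\`es map may be a segment of $\HK$. Our first result shows that a finite tree takes the place of Trucco's finitely many cycles. Here $\GO$ denotes the grand orbit.

\begin{introtheorem}\label{theo:A}
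Let $K$ be of discrete type and let $R\in K(z)$ be a tame rational map of degree $d\ge2$. Then the following statements hold:
\begin{enumerate}
\item A point of $\JR\cap\HK$ is preperiodic if and only if it is of type II.
\item There is a finite tree $Y\subseteq\HK$, with endpoints of type II, such that $\JR\cap Y$ is forward invariant and $\GO(\JR\cap Y)$ is the set of all Julia points of type II or III.
\item Every point of $\JR\cap\HK$ is the limit, along a segment, of Julia points of type II.
\end{enumerate}
In particular, $\JR\cap\HK$ is the closure, for the hyperbolic distance, of the union of the grand orbits of the type II cycles in $\JR$.
\end{introtheorem}

For polynomials this reduces to Trucco's theorem (Remark~\ref{rem:poly}). For rational maps it gives the nonwandering statement in every degree.

\begin{introcorollary}\label{cor:B}
Let $K$ be of discrete type and let $R\in K(z)$ be a tame rational map of degree $\ge2$. Then every wandering Fatou component is eventually mapped onto a direction at a periodic point of type II. In particular, it lies in the basin of a periodic orbit.
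\end{introcorollary}

This answers Benedetto's question for all rational maps over fields of discrete type. Some hypothesis on $K$ is needed. Over other fields there are counterexamples among tame polynomials~\cite{trucco15} and among Latt\`es maps (see the introduction of~\cite{rl25}).

The main step is the following estimate, which needs no hypothesis on $K$. We denote by $h(x)$ the hyperbolic distance from $x$ to the Gauss point.

\begin{introtheorem}\label{theo:C}
Let $R\in K(z)$ be a tame rational map of degree $d\ge2$. There is a constant $C$ such that
\[h(R^n(x))\le d^{2d-2}\,h(x)+C\]
for all $x\in\JR\cap\HK$ and all $n\ge0$.
\end{introtheorem}

Trucco~\cite[Proposition 7.1]{trucco} proved a bound of this kind for $\omega$-limit sets of polynomials, using that first entry maps have bounded degree, an idea from complex dynamics (see~\cite{qiuyin}). His proof runs along a dynamically defined subdivision of the convex hull of the Julia set. We keep the bounded degree idea, and replace the subdivision by the forward images of a single finite tree. Once orbits are bounded, we follow Trucco in perturbing the map to one with algebraic coefficients, and Benedetto~\cite{ben05} in exploiting the discreteness of the valuation. For a related lower bound on the diameters of Julia points, when the Lyapunov exponent vanishes, see Favre and Rivera-Letelier~\cite[Th\'eor\`eme B]{frl}.

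It remains to ask whether tameness is needed when the coefficients are algebraic. The examples of~\cite{ben02} are obtained by a limit process in $\C_p$, and the \emph{no wandering domains conjecture} asserts that a rational map defined over a finite extension of $\Q_p$ has no wandering Fatou component; see~\cite{ben00}, \cite{rl05} and question (1) in~\cite{ben05}. Benedetto~\cite{ben00} proved this for maps without wild recurrent critical points in the Julia set. Rivera-Letelier~\cite{rl05} showed that maps with such critical points exist. Our last result is that the conjecture is false.

\begin{introtheorem}\label{theo:D}
For every prime $p$ there is a polynomial $P\in\Q_p[z]$ which, acting on the Berkovich line over $\C_p$, has a wandering Fatou component that is not in the basin of any periodic orbit.
\end{introtheorem}

The polynomial is infinitely renormalizable at a wild critical point, in the generalized sense used by Lyubich and Milnor for the Fibonacci map~\cite{lyumil}. As in~\cite{ben02}, wild ramification supplies the contraction. The difference is that here a fixed amount of contraction is gained at each of infinitely many scales, which allows the whole construction to take place over $\Q_p$. We do not treat local fields of positive characteristic, and we do not know whether the coefficients of $P$ can be taken algebraic over $\Q$.

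\subsection{Outline of the paper}

Section~\ref{sec:back} collects the facts about the Berkovich line that we use. Theorem~\ref{theo:C} is proved in Section~\ref{sec:bounded}. In Section~\ref{sec:discrete} we show that, over a field of discrete type, a rational map respects a simplicial tree on any bounded part of $\HK$. Section~\ref{sec:julia} contains the proofs of Theorem~\ref{theo:A} and Corollary~\ref{cor:B}. Section~\ref{sec:wild}, which is independent of Sections~\ref{sec:bounded}--\ref{sec:julia}, contains the proof of Theorem~\ref{theo:D}.

\section{Background}\label{sec:back}

The results quoted in this section can be found in \cite[Chapters 2, 9, 10]{br} and \cite[Chapters 6--8]{benbook}; see also~\cite{rl03}.

\subsection{The Berkovich projective line}

The space $\PK$ is a tree whose points are of type I (classical), II, III or IV. Points of type I and IV are ends of the tree. We write $[x,y]$ for the segment joining $x$ and $y$, and $\conv$ for the convex hull. A \emph{finite tree} is the convex hull of a finite set. The hyperbolic distance on $\HK$ is denoted by $\dH$, and $\abs S$ is the total length of a finite union $S$ of intervals in $\HK$. Topological terms refer to the weak topology. A weakly open set meets $\HK$ in a set which is open for $\dH$.

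A \emph{direction} at $x$ is a connected component of $\PK\setminus\{x\}$. A direction $D$ at a point $x$ of type II or III is called an \emph{open ball}, and $\partial D=x$. There are two directions at a point of type III and infinitely many at a point of type II. Every neighborhood of $x$ contains all but finitely many directions at $x$.

We root the tree at the Gauss point $o$, and call $h(x)=\dH(o,x)$ the \emph{depth} of $x$. If $x\in[o,y]$ we say that $x$ is \emph{above} $y$, that $y$ is \emph{below} $x$, and that the two points are \emph{comparable}. Put
\[B(x)=\{y\in\PK\mid x\in[o,y]\}.\]
The set $B(x)\setminus\{x\}$ is open, and $B(x)$, $B(y)$ are disjoint when $x$, $y$ are incomparable.

\subsection{The action of a rational map}

A nonconstant rational map $R$ acts continuously on $\PK$, has finite fibers and preserves types. The local degree $\deg_x(R)\in\{1,\dots,\deg R\}$ is multiplicative under composition. We will use the following three facts.

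\begin{itemize}
\item[(R1)] Every segment of $\HK$ can be cut at finitely many points of type II into pieces with the following property. The local degree is a constant $\lambda$ on the interior of the piece, and $R$ maps the piece homeomorphically onto a segment, multiplying distances by $\lambda$.

\item[(R2)] Let $x\in\HK$. A short initial segment of a direction $D$ at $x$ is mapped into a direction $R_*D$ at $R(x)$, with lengths multiplied by an integer $m(D)\ge1$. The sum of the $m(D)$ over all directions with a given image is $\deg_x(R)$. If $x$ is of type II, then $R(D)=R_*D$ for all but finitely many $D$.

\item[(R3)] The image of an open ball $D$ is either $\PK$ or the open ball $R_*D$. In the second case $R$ maps each segment $[x,\partial D]$, with $x\in D$, homeomorphically onto $[R(x),R(\partial D)]$. It also maps each closed ball in $D$ onto a closed ball in $R(D)$, boundary point to boundary point.
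\end{itemize}

By (R1), $R$ multiplies hyperbolic distances by at most $\deg R$, and the image of a finite tree of $\HK$ is a finite tree.

\begin{remark}\label{rem:transverse}
Let $x$ be interior to a piece $I$ as in (R1). The two directions at $x$ along $I$ have $m(D)=\deg_x(R)$. So, by (R2), no other direction at $x$ is sent by $R_*$ to a direction along $R(I)$.
\end{remark}

From now on $R$ has degree $d\ge2$, and we put
\[T=\conv\big(\{o\}\cup R^{-1}(o)\big).\]
This is a finite tree with endpoints of type II. Away from $T$ the map preserves the order, as a polynomial does.

\begin{lemma}\label{lem:order}
If $D$ is an open ball disjoint from $T$, then $R(D)$ is an open ball which does not contain $o$. If $x\notin T$, then $R(x)\ne o$ and $R(B(x))=B(R(x))$.
\end{lemma}
\begin{proof}
Since $R(D)$ omits $o$, the first claim follows from (R3). For the second, apply (R3) to the component of $\PK\setminus T$ containing $x$.
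\end{proof}

\subsection{The critical set}

Let $\Crit(R)=\{x\in\PK\mid\deg_x(R)\ge2\}$, and let $\CritI(R)$ be the set of its classical points.

\begin{definition}\label{def:tame}
The map $R$ is \emph{tame} if $\CritI(R)$ is finite and $\Crit(R)$ is contained in $\conv(\CritI(R))$.
\end{definition}

It is equivalent to ask that $\Crit(R)$ be contained in a finite tree, and this holds if the residual characteristic is $0$ or larger than $d$; see~\cite{faber}. The tame polynomials of~\cite{trucco} are tame in this sense. A tame map has at most $2d-2$ classical critical points. We put
\[\Gamma=\conv\big(T\cup\CritI(R)\big),\]
so that the local degree of a tame map is $1$ outside $\Gamma$.

\begin{lemma}\label{lem:antichain}
Let $R$ be tame. A set of pairwise incomparable points contains at most $2d-2$ points of $\Gamma\setminus T$.
\end{lemma}
\begin{proof}
If $x\notin T$, then the complement of $B(x)$ is convex and contains $T$. If moreover $x\in\Gamma$, then $B(x)$ must contain a classical critical point. Incomparable points give disjoint sets $B(x)$.
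\end{proof}

\subsection{Julia and Fatou sets}

A point belongs to $\JR$ if and only if, for each of its neighborhoods $U$, the sets $R^n(U)$ cover $\HK$. The Julia set is closed and totally invariant, and its complement is the Fatou set $\FR$. We will often use this in the following form.

\begin{remark}\label{rem:fatou}
If $U$ is open and no $R^n(U)$ contains $o$, then $U\subseteq\FR$.
\end{remark}

A periodic point in $\JR\cap\HK$ is of type II. A point $x\in\HK$ with $R^n(x)=x$ and $\deg_x(R^n)\ge2$ belongs to $\JR$, and so does every repelling classical periodic point.

The map $R$ sends Fatou components onto Fatou components. A component is \emph{wandering} if its iterates are pairwise distinct. It is \emph{in the basin} of a periodic orbit if that orbit is the $\omega$-limit set of each of its points. For a polynomial, the Julia set is the boundary of the set of nonescaping points, and every Fatou component other than the basin of $\infty$ is an open ball not containing $\infty$.

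\section{Orbits in the Hyperbolic Space}\label{sec:bounded}

In this section $R$ is tame and $K$ is arbitrary. Put
\[M=d^{2d-2}\qquad\text{and}\qquad S_0=T\cup R(T).\]
Both $T$ and $R(T)$ contain $o$, so $S_0$ is a finite tree, with endpoints of type II. Given a finite tree $S\subseteq\HK$ containing $S_0$, let
\[X_n=S\cup R(S)\cup\dots\cup R^n(S),\qquad X(S)=\bigcup_{n\ge0}X_n.\]
Since $S$ meets $R(S)$, each $X_n$ is a finite tree containing $o$. The key to Theorem~\ref{theo:C} is the following proposition.

\begin{proposition}\label{prop:bound}
If $x\in X(S)$ and $B(x)$ meets $\JR$, then $h(x)\le M\abs S$.
\end{proposition}

\subsection{Key lemma and proof of Proposition~\ref{prop:bound}}

The \emph{age} of a point $y\in X(S)$ is the least $n$ such that $y\in X_n$.

\begin{lemma}\label{lem:key}
Let $y\in X(S)$ have age $a$, and suppose that $B(y)$ meets $\JR$. Let $s\in S$ satisfy $R^a(s)=y$. Then $s,R(s),\dots,R^a(s)$ are pairwise incomparable, and $\deg_s(R^a)\le M$.
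\end{lemma}
\begin{proof}
We may assume $a\ge1$. Put $y_i=R^i(s)$. The age of $y_i$ is exactly $i$, since otherwise $y$ would have age less than $a$. For $i<a$ we have $y_i\notin T$, since otherwise $y_{i+1}\in S$ would have age $0$. By Lemma~\ref{lem:order},
\[R(B(y_i))=B(y_{i+1})\qquad\text{for }0\le i<a.\]
It follows that every $B(y_i)$ meets $\JR$. None of them contains $o$.

Let $i<j\le a$. If $y_j$ were above $y_i$, then $y_j\in[o,y_i]\subseteq X_i$, contradicting the age of $y_j$. Suppose that $y_j$ is strictly below $y_i$. The open set $U=B(y_i)\setminus\{y_i\}$ then satisfies
\[R^{j-i}(U)\subseteq B(y_j)\subseteq U.\]
So all its iterates lie in $B(y_i)\cup\dots\cup B(y_j)$ and omit $o$. By Remark~\ref{rem:fatou} we get $B(y_j)\subseteq\FR$, a contradiction.

Thus the $y_i$ are pairwise incomparable. By Lemma~\ref{lem:antichain}, at most $2d-2$ of $y_0,\dots,y_{a-1}$ are critical, and the bound on the degree follows.
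\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Let $n$ be the age of $x$. Then $[o,x]\subseteq X_n$, and $B(y)$ meets $\JR$ for each $y\in[o,x]$. For $0\le a\le n$, let $I_a$ be the set of points of $[o,x]$ of age $a$. It is an interval, possibly empty. Put
\[Z_a=S\cap R^{-a}(I_a).\]
By (R1), $Z_a$ is a finite union of intervals and points. We have $R^a(Z_a)=I_a$, and by Lemma~\ref{lem:key} the local degree of $R^a$ on $Z_a$ is at most $M$. Hence $\abs{I_a}\le M\abs{Z_a}$.

The sets $Z_a$ are pairwise disjoint. Indeed, if $s\in Z_a\cap Z_b$ with $a<b$, then $R^a(s)$ and $R^b(s)$ both lie on $[o,x]$, contradicting Lemma~\ref{lem:key} for $y=R^b(s)$. Therefore
\[h(x)=\sum_{a=0}^n\abs{I_a}\le M\sum_{a=0}^n\abs{Z_a}\le M\abs S.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{theo:C}}

Let $x\in\JR\cap\HK$ and take $S=S_0\cup[o,x]$. Each $R^n(x)$ is a Julia point in $X(S)$, so Proposition~\ref{prop:bound} gives $h(R^n(x))\le M\,h(x)+M\abs{S_0}$.\qed

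\section{Discrete Trees}\label{sec:discrete}

In this section and the next, $K$ is of discrete type, with subfield $k$, and $R$ is tame. The letter $F$ denotes a finite extension of $k$ inside $K$. Such a field is discretely valued.

Let $V_F$ be the orbit of $o$ under $\PGL_2(F)$, and let $\cT_F=\conv(V_F)$. This is the Bruhat--Tits tree of $F$. It is a simplicial tree, not necessarily locally finite, with vertex set $V_F$, and all its edges have the same length $\ell_F$. The elements algebraic over $k$ are dense in $K$ and take all the values in $\abs{K^\times}$. So, by enlarging $F$, we can make $V_F$ contain any given finite set of type II points, and we can make $\ell_F\le1$.

Edges are open segments. For an edge $e$, let $D(e)$ be the direction at the upper endpoint of $e$ which contains $e$. It is an open ball which does not contain $o$.

\subsection{The action on vertices}

\begin{lemma}\label{lem:alg}
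If $Q\in F(z)$ is nonconstant, then $Q(V_F)\subseteq V_F$.
\end{lemma}
\begin{proof}
After composing $Q$ with an element of $\PGL_2(F)$, it suffices to show that $Q(o)\in V_F$. Write $Q=f/g$ with $f,g\in F[z]$. The polynomials with integral coefficients in the plane $Ff+Fg$ form a free module of rank $2$ over the valuation ring of $F$. The reductions of a basis $f_1,g_1$ of this module are linearly independent: otherwise some primitive combination of $f_1,g_1$ would be divisible, within the module, by a uniformizer. So $f_1/g_1$ has nonconstant reduction, that is, it fixes $o$. Since $Q=A\circ(f_1/g_1)$ for some $A\in\PGL_2(F)$, we get $Q(o)=A(o)$.
\end{proof}

The next lemma is the analogue for rational maps of the perturbation argument in~\cite[Section 7]{trucco}.

\begin{lemma}\label{lem:perturb}
Given $\rho>0$, there is a finite extension $F_0$ of $k$ such that, for every $F\supseteq F_0$,
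\[R\big(V_F\cap\{h\le\rho\}\big)\subseteq V_F.\]
\end{lemma}
\begin{proof}
Let $\dist$ be the chordal distance on $\mathbb P^1(K)$, and fix $0<\e<\exp(-h(R(o))-d\rho)$. Write $R=[f:g]$ with homogeneous polynomials $f,g$. There is $c>0$ such that $\max\{\abs{f(z)},\abs{g(z)}\}\ge c\lVert z\rVert^d$ on $K^2$. Changing the coefficients by less than $c\e$, we obtain a map $Q$ of degree $d$, with coefficients in a finite extension $F_0$ of $k$, such that $\dist(R(z),Q(z))\le\e$ for all $z\in\mathbb P^1(K)$. By Lemma~\ref{lem:alg}, it suffices to prove that $R(x)=Q(x)$ for each type II point $x$ with $h(x)\le\rho$.

By (R2), we can choose classical points $z_1,z_2,z_3$ such that the $R(z_i)$ lie in three distinct directions at $R(x)$ not containing $o$, and the $Q(z_i)$ lie in three distinct directions at $Q(x)$. The segments from $o$ to two classical points $w,w'$ separate at depth $-\log\dist(w,w')$, and
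\[h(R(x))\le h(R(o))+d\rho<-\log\e.\]
So $Q(z_i)$ lies in the same direction at $R(x)$ as $R(z_i)$. In a tree, at most one point has three given points in three distinct directions. Hence $R(x)=Q(x)$.
\end{proof}

\subsection{The action on edges}

Let $S\supseteq S_0$ be a finite tree with endpoints of type II, and let $\rho\in\log\abs{K^\times}$ satisfy $\rho\ge M\abs S+1$. Then $\Gamma_\rho=\Gamma\cap\{h\le\rho\}$ is a finite tree with endpoints of type II. Cut it into finitely many pieces as in (R1).

\begin{definition}
The field $F$ is \emph{adapted} to $(S,\rho)$ if $\ell_F\le1$, if $V_F$ contains the endpoints of $S$ and of the pieces of $\Gamma_\rho$, and if the conclusion of Lemma~\ref{lem:perturb} holds for $F$. An edge of $\cT_F$ is \emph{shallow} if it is contained in $\{h\le\rho\}$.
\end{definition}

Every sufficiently large $F$ is adapted. We fix one for the rest of the section. Only finitely many shallow edges are contained in $\Gamma$.

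\begin{lemma}\label{lem:edge}
Let $e$ be a shallow edge. The local degree is a constant $\lambda(e)$ on $e$, and $R$ maps $\overline e$ onto a segment joining two vertices, multiplying distances by $\lambda(e)$. If $e\not\subseteq\Gamma$, then $R(e)$ is an edge and $R(D(e))=D(R(e))$.
\end{lemma}
\begin{proof}
The endpoints of $e$ are mapped to vertices. If $e\subseteq\Gamma$, then $e$ lies in one piece of $\Gamma_\rho$, and the claim follows. Otherwise $e$ is disjoint from $\Gamma$, because $\Gamma_\rho$ is a subcomplex of $\cT_F$. Then $D(e)$ is also disjoint from $\Gamma$, because the segment from $o$ to any point of $D(e)$ meets $e$. So the local degree is $1$ on $D(e)$. By Lemma~\ref{lem:order}, (R3) and (R1), the segment $\overline e$ is mapped isometrically onto a segment joining two vertices, which must be a closed edge, and $R(D(e))=D(R(e))$.
\end{proof}

In particular, $R$ maps $\cT_F\cap\{h\le\rho-1\}$ into $\cT_F$.

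\begin{lemma}\label{lem:return}
The orbit of a point $x\in\JR\cap S$ is contained in $\cT_F\cap\{h\le\rho-1\}$ and visits $\Gamma$ infinitely many times.
\end{lemma}
\begin{proof}
Put $x_n=R^n(x)$. Proposition~\ref{prop:bound} gives $h(x_n)\le\rho-1$, so $x_n\in\cT_F$ by induction. Suppose that $x_n\notin\Gamma$ for all $n\ge N$. Let $e_n$ be the edge which contains $x_n$ or has $x_n$ as its lower endpoint. It is shallow and not contained in $\Gamma$. By Lemma~\ref{lem:edge}, $R(e_n)=e_{n+1}$ and $R(D(e_n))=D(e_{n+1})$ for $n\ge N$. By Remark~\ref{rem:fatou} we get $x_N\in D(e_N)\subseteq\FR$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:typeII}
Every Julia point of type II is preperiodic.
\end{corollary}
\begin{proof}
Given such a point $x$, take $S=S_0\cup[o,x]$ and an adapted field with $x\in V_F$. By Lemma~\ref{lem:return}, the orbit of $x$ consists of vertices and visits the finite set $V_F\cap\Gamma_\rho$ infinitely many times.
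\end{proof}

\subsection{An invariant tree}

We say that an edge $e$ is \emph{active} if $e\subseteq X(S)$ and $D(e)$ meets $\JR$. By Proposition~\ref{prop:bound}, the upper endpoint of an active edge has depth at most $\rho-1$. So active edges are shallow.

\begin{proposition}\label{prop:tree}
There is a finite tree $Y$ with endpoints in $V_F$ such that
\[S\subseteq Y\subseteq X(S)\qquad\text{and}\qquad R(\JR\cap Y)\subseteq\JR\cap Y.\]
\end{proposition}
\begin{proof}
For active edges $e,e'$, write $e\to e'$ if $e'\subseteq R(e)$. Each active edge has finitely many successors. Let $\cE$ be the set of active edges that can be reached, by a possibly empty path, from an active edge of $S$.

We claim that $\cE$ is finite. Otherwise K\"onig's lemma gives an infinite path $e_0\to e_1\to\cdots$ of pairwise distinct active edges. For $n$ larger than some $N$ the edge $e_n$ is not contained in $\Gamma$, so $R(D(e_n))=D(e_{n+1})$ by Lemma~\ref{lem:edge}. Then $D(e_{N+1})\subseteq\FR$ by Remark~\ref{rem:fatou}, which is impossible for an active edge.

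Let $Y_1$ be the union of $S$ and of the segments $R(\overline e)$ with $e\in\cE$. It is a finite union of edges and vertices, contained in $X(S)$. Let $Z$ be the union of the forward orbits of the vertices in $\JR\cap Y_1$. By Proposition~\ref{prop:bound}, Lemma~\ref{lem:perturb} and Corollary~\ref{cor:typeII}, $Z$ is a finite set of vertices. A point of $\JR\cap Y_1$ which is not a vertex lies on an edge of $\cE$, so its image is in $Y_1$. Thus $\JR\cap(Y_1\cup Z)$ is forward invariant. It contains $\JR\cap S$, so it equals
\[\JR\cap X(S)=\bigcup_{n\ge0}R^n(\JR\cap S).\]
Since $X(S)$ is convex, the tree $Y=\conv(Y_1\cup Z)$ is contained in $X(S)$, and $\JR\cap Y=\JR\cap X(S)$ is forward invariant.
\end{proof}

\section{Nonclassical Julia Points}\label{sec:julia}

We first approximate Julia points of type III and IV by Julia points of type II.

\begin{lemma}\label{lem:III}
A Julia point $x$ of type III is the limit, along a segment, of Julia points of type II.
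\end{lemma}
\begin{proof}
Choose $S$ containing $x$, an adapted field $F$, and $Y$ as in Proposition~\ref{prop:tree}. Each $R^n(x)$ lies on an active edge $e_n$ of $Y$, and $e_{n+1}\subseteq R(e_n)$. Let $I_n\subseteq\overline{e_0}$ be the segment containing $x$ which $R^n$ maps homeomorphically onto $\overline{e_n}$, multiplying distances by $s_n=\lambda(e_0)\cdots\lambda(e_{n-1})$.

Suppose that $(s_n)$ is bounded. Then for large $n$ the map $R$ sends $e_n$ isometrically onto $e_{n+1}$. As $Y$ has finitely many edges, some iterate of $R$ is an isometry of some $e_n$ onto itself. Its square fixes $R^n(x)$. This is impossible, since periodic Julia points in $\HK$ are of type II.

Hence $s_n\to\infty$, and there are arbitrarily large $n<n'$ with $e_n=e_{n'}$ and $s_n<s_{n'}$. The map $R^{n'-n}$ sends the subsegment $R^n(I_{n'})$ of $\overline{e_n}$ onto $\overline{e_n}$, expanding distances. So it has a fixed point there, of local degree at least $2$. This is a Julia point of type II, and so is its preimage in $I_{n'}$. Finally, $\abs{I_{n'}}=\ell_F/s_{n'}$ tends to $0$.
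\end{proof}

\begin{lemma}\label{lem:IV}
A Julia point $x$ of type IV is the limit of Julia points of type II in $[o,x]$.
\end{lemma}
\begin{proof}
Put $x_n=R^n(x)$. By Theorem~\ref{theo:C} we can choose $\rho$ with $h(x_n)\le\rho-1$ for all $n$, and a field $F$ adapted to $(S_0,\rho)$. Let $t_n$ be the lowest point of $[o,x_n]\cap\Gamma$. Since $\Gamma$ has no point of type IV, the number $\delta_n=\dH(t_n,x_n)$ is positive.

Let $x_n(\delta)$ be the point of $[o,x_n]$ at distance $\delta$ from $x_n$, and let $D_n(\delta)$ be the direction at $x_n(\delta)$ containing $x_n$. If $0<\delta\le\delta_n$, then $D_n(\delta)$ is disjoint from $\Gamma$. So Lemma~\ref{lem:order}, (R3) and (R1) give
\begin{equation}\label{eq:follow}
R(x_n(\delta))=x_{n+1}(\delta),\qquad R(D_n(\delta))=D_{n+1}(\delta)\qquad(0<\delta\le\delta_n).
\end{equation}
As $x$ is a Julia point, Remark~\ref{rem:fatou} implies $\inf\delta_n=0$.

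Call $n$ a \emph{record} if $\delta_n<\delta_j$ for all $j<n$. There are infinitely many records. Let $n<n'$ be consecutive ones, and put $v_j=x_j(\delta_n)$ for $0\le j\le n'$. Formula \eqref{eq:follow} holds with $\delta=\delta_n$ at all times before $n'$, so $v_j=R^j(v_0)$. Moreover $v_n=t_n$, and $v_{n'}$ is strictly above $t_{n'}$. In particular $v_n$ and $v_{n'}$ lie in $\Gamma_\rho$, and $v_j\in\cT_F$ for $n\le j\le n'$.

We claim that $v_{n'}$ is a vertex. Otherwise no $v_j$ with $n\le j\le n'$ is a vertex, so each of them lies on a shallow edge $e_j$, and $e_{j+1}\subseteq R(e_j)$. The direction $D_n(\delta_n)$ is disjoint from $\Gamma$ while $e_n\subseteq\Gamma$, so this direction is not along $e_n$. By Remark~\ref{rem:transverse} and induction, $D_{n'}(\delta_n)$ is not along $e_{n'}$. But it contains the segment $]v_{n'},t_{n'}]$, which lies in $\cT_F$. This contradiction proves the claim.

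Thus $v_{n'}$ is one of the finitely many vertices of $\Gamma_\rho$, and it is at distance $\delta_n$ from the Julia point $x_{n'}$. The vertices of $\Gamma_\rho$ in $\FR$ are at positive distance from $\JR\cap\HK$. So $v_{n'}\in\JR$ when the record $n$ is large, and then $v_0=x_0(\delta_n)$ is a Julia point of type II.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:A} and Corollary~\ref{cor:B}}

\begin{proof}[Proof of Theorem~\ref{theo:A}]
Statement (i) follows from Corollary~\ref{cor:typeII}, since periodic points in $\JR\cap\HK$ are of type II and $R$ preserves types. Statement (iii) follows from Lemmas~\ref{lem:III} and~\ref{lem:IV}.

To prove (ii), call a Julia point $x$ of type II or III \emph{terminal} if its orbit never meets $T$. In that case $B(x)\setminus\{x\}\subseteq\FR$, by Lemma~\ref{lem:order} and Remark~\ref{rem:fatou}. So distinct terminal points are incomparable, and by Lemma~\ref{lem:antichain} only finitely many of them lie in $\Gamma$. Choose a finite tree $S$, with endpoints of type II, which contains these points and $S_0$. Let $Y$ be given by Proposition~\ref{prop:tree}.

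Let $x$ be any Julia point of type II or III. It lies in some finite tree with endpoints of type II, so its orbit meets $\Gamma$ by Lemma~\ref{lem:return}. Therefore the orbit meets $T$ or contains a terminal point of $\Gamma$. In both cases it meets $Y$. Conversely, all points of $\GO(\JR\cap Y)$ are Julia points of type II or III.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $Y\subseteq\cT_F$ be the tree of the previous proof. Let $U$ be a wandering component and put $U_n=R^n(U)$. These sets are pairwise disjoint. Replacing $U$ by an iterate, we may assume that none of them contains a vertex of $Y$.

We claim that no $U_n$ meets $Y$. Otherwise a component $I$ of $U_n\cap Y$ is an open interval inside an edge of $Y$, with endpoints in $\JR$. That edge is active. By Lemma~\ref{lem:edge}, $R(I)\subseteq U_{n+1}$ is an open interval of length at least $\abs I$. Its endpoints lie in $\JR\cap Y$, so $R(I)\subseteq Y$, and again it lies inside an edge. Repeating, we find infinitely many disjoint intervals of length at least $\abs I$ in $Y$. This is absurd.

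In particular $o\notin U_n$. Let $b_n\in\JR$ be the boundary point of $U_n$ which is above all points of $U_n$, and let $D_n$ be the direction at $b_n$ containing $U_n$. The segment from $o$ to any point of $D_n$ meets $U_n$, so $D_n$ is disjoint from $Y$, and hence from $T$. By Lemma~\ref{lem:order} and (R3), for $u\in U_n$ the segment $]b_n,u]$ is mapped onto $]R(b_n),R(u)]\subseteq U_{n+1}$, with $R(b_n)\in\JR$ above $R(u)$. Hence $R(b_n)=b_{n+1}$ and $R(D_n)=D_{n+1}$. By Remark~\ref{rem:fatou} each $D_n$ lies in $\FR$, so $U_n=D_n$.

The point $b_0$ is of type II or III, so $b_n\in Y$ for some $n$ by Theorem~\ref{theo:A}(ii). If it were of type III, then $b_n$ would lie on an edge of $Y$ and $D_n$ would meet that edge. So $b_0$ is of type II, and it is preperiodic by Theorem~\ref{theo:A}(i). For large $n$ the $U_n$ are thus pairwise distinct directions at the points of a cycle, and they converge to that cycle.
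\end{proof}

\begin{remark}\label{rem:poly}
Let $R$ be a polynomial. At a Julia point, every direction not containing $\infty$ lies in $\FR$. So a segment contains at most two Julia points. Hence $\JR\cap Y$ is finite, and by Theorem~\ref{theo:A}(iii) every point of $\JR\cap\HK$ is of type II. It follows that $\JR\cap\HK$ is a finite union of grand orbits of cycles, which is~\cite[Theorem A]{trucco}.
\end{remark}

\section{Polynomials with Coefficients in $\Q_p$}\label{sec:wild}

In this section we prove Theorem~\ref{theo:D}. We write $v$ for the $p$-adic valuation and $\go$ for the closed unit ball of $\C_p$.

We construct $P$ together with scales $\sigma_n\to0$ at which the dynamics looks the same. At scale $\sigma_n$ there is a central branch of degree $q$ around the critical point $0$, and there are two expanding branches around $\pm\sigma_n$. They will be described by power series $g_n$ and $H_n$. The expanding branches are used to steer the critical orbit and to produce the next scale. The central branch, which is wildly ramified, carries a ball from each scale to the next one.

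\subsection{The family}

Put $t=2p+2$, choose a prime $\nu\ge t+3$, and let
\[\pi=p^p,\qquad m=p^\nu,\qquad\e=p^{t+1}.\]
Note that $p^2\e$ divides $m$. By the Chinese remainder theorem there is a positive even integer $q$ such that
\begin{equation}\label{eq:q}
q\equiv1\pmod\nu\qquad\text{and}\qquad 2q\in\pi m(1+m\Z_p).
\end{equation}
Then $v(q)=\nu+p-v(2)\ge\nu+1$, so $q\ge2^{\nu+1}\ge3\nu+1$. The positive integer $a=p(q-1)/\nu$ satisfies
\begin{equation}\label{eq:a}
p\mid a\qquad\text{and}\qquad m^a=\pi^{q-1}.
\end{equation}

To keep track of the dependence on parameters, we first treat them as variables. Let $\cA$ be the $p$-adic completion of the polynomial ring over $\Z_p$ in variables $\theta$ and $\xi_n,\eta_n$ for $n\ge0$. Let $\cB=\cA\langle z\rangle$ be the ring of power series over $\cA$ whose coefficients tend to $0$. Both rings are $p$-adically complete and torsion free. Elements of $\cB$ can be composed, and evaluated at elements of $\cA$. The set $1+p\cB$ is a multiplicative group. We write $O(r)$ for an element of $r\cB$, or of $r\cA$ when $z$ does not appear.

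Put
\begin{equation}\label{eq:par}
\kappa=-\frac{\pi^q}{2}(1+p^t\theta),\qquad\lambda_n=\pi(1+p^t\xi_n),\qquad c_n=1+\frac mp\,\eta_n.
\end{equation}
Our polynomial is
\begin{equation}\label{eq:P}
P(z)=\Phi(z^q),\qquad\text{where}\quad\Phi(w)=\Big(c_0+\frac w\kappa\Big)(1-w)^q+\frac{w(w-1)}{qm}.
\end{equation}
It depends only on $\theta$ and $\eta_0$. The other variables will record its renormalizations.

\begin{lemma}\label{lem:root}
For $Z\in\cB$, the binomial series defines a $q$-th root
\[(1+qmZ)^{1/q}=1+mZ(1+O(\e))\in\cB.\]
\end{lemma}
\begin{proof}
The coefficient of $Z^j$ is $\frac{m^j}{j!}\prod_{i<j}(1-iq)$. Since $v(j!)\le j-1$, its valuation is at least $\nu+(j-1)(\nu-1)$, and $\nu-1\ge t+1$.
\end{proof}

\begin{definition}
A pair $(E,H)$ of elements of $\cB$ is \emph{admissible} if
\[E(z)=1+O(\e)\qquad\text{and}\qquad H(z)=1+mz\,(u+O(\e))\]
for some $u\in1+p^t\cA$.
\end{definition}

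\begin{lemma}\label{lem:start}
There is an admissible pair $(E_0,H_0)$ such that
\[\Phi\big(\kappa(z-c_0)E_0(z)\big)=z\qquad\text{and}\qquad\Phi\big(H_0(z)^q\big)=z.\]
\end{lemma}
\begin{proof}
As $pq\ge3\nu+p$, the element $\kappa$ is divisible by $qm^2$. Also $(qm)^q/\kappa$ is divisible by $m$, because $q\,v(qm)-pq\ge q(2\nu-1)$. Therefore
\begin{align*}
\Phi(\kappa z)&=(c_0+z)(1-\kappa z)^q+\frac{\kappa z(\kappa z-1)}{qm}=c_0+z(1+O(m)),\\
\Phi(1+qmz)&=\Big(c_0+\frac{1+qmz}{\kappa}\Big)(qmz)^q+z(1+qmz)=z(1+O(m)).
\end{align*}
A series $z(1+m\varphi(z))$ with $\varphi\in\cB$ has a right inverse of the same form, namely the fixed point of the contraction $\psi\mapsto z-m\psi\cdot(\varphi\circ\psi)$ of $z\cB$. So there are $\psi_0,\psi_1\in z(1+m\cB)$ with
\[\Phi(\kappa\psi_0(z))=c_0+z\qquad\text{and}\qquad\Phi(1+qm\psi_1(z))=z.\]
Take $E_0(z)=\psi_0(z-c_0)/(z-c_0)$ and $H_0=(1+qm\psi_1)^{1/q}$.
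\end{proof}

\subsection{Renormalization}

We define admissible pairs $(E_n,H_n)$ recursively. We write $H_n^j$ for the $j$-th \emph{iterate} of $H_n$, and $H_n(z)^q$ for a power. Given $(E_n,H_n)$, put
\[b_n=-H_n^2(0),\qquad\gamma_n=(b_n-c_n)E_n(b_n),\qquad g_n(z)=\frac{(z-c_n)E_n(z)}{\gamma_n}.\]
Since $b_n=-1+O(m)$ and $c_n=1+O(p\e)$, both $b_n-c_n$ and $\gamma_n$ are of the form $-2(1+O(\e))$. Hence
\begin{equation}\label{eq:g}
g_n(b_n)=1\qquad\text{and}\qquad-2g_n(z)=z-1+O(\e).
\end{equation}
Let $\Delta_n(y,y')=(H_n^a(y)-H_n^a(y'))/(y-y')$, a power series in two variables, and define
\begin{align}
E_{n+1}(z)&=m^{-a}\,\Delta_n(\lambda_nz,\lambda_nc_{n+1})\,E_n\big(H_n^a(\lambda_nz)\big),\label{eq:E}\\
H_{n+1}(z)&=\Big(g_n\big(-H_n^2(\lambda_nz)\big)\Big)^{1/q}.\label{eq:H}
\end{align}

\begin{lemma}\label{lem:renorm}
The pair $(E_{n+1},H_{n+1})$ is well defined and admissible.
\end{lemma}
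\begin{proof}
Let $u$ be the constant attached to $H_n$. The divided difference of $H_n$ is $m$ times a series congruent to $u$ modulo $\e$. So the divided difference of $H_n^j$ is $m^j$ times a series congruent to $u^j$ modulo $\e$. As $p\mid a$, we have $u^a=1+O(\e)$. Hence $E_{n+1}=1+O(\e)$.

Now let $y=-H_n^2(\lambda_nz)$. Then
\[y-b_n=-m^2\lambda_nz\,(u^2+O(\e))\qquad\text{and}\qquad\frac{E_n(y)}{E_n(b_n)}=1+(y-b_n)\,O(\e).\]
Since $b_n-c_n=-2(1+O(\e))$, we obtain
\[g_n(y)=\Big(1+\frac{y-b_n}{b_n-c_n}\Big)\frac{E_n(y)}{E_n(b_n)}=1+\frac{m^2\lambda_n}{2}\,z\,(u^2+O(\e)).\]
By \eqref{eq:q} we have $m^2\lambda_n/2=qm(\lambda_n/\pi)(1+O(m))$. Thus
\[g_n(y)=1+qmz\,(u'+O(\e)),\qquad\text{where}\quad u'=u^2\lambda_n/\pi\in1+p^t\cA.\]
Lemma~\ref{lem:root} gives $H_{n+1}=1+mz(u'+O(\e))$.
\end{proof}

\subsection{Choice of the parameters}

Assigning values in $\Z_p$ to the variables gives homomorphisms $\cA\to\Z_p$ and $\cB\to\Z_p\langle z\rangle$, which are compatible with composition.

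\begin{proposition}\label{prop:param}
The variables $\theta,\xi_n,\eta_n$ can be given values in $\Z_p$ so that, for all $n\ge0$,
\begin{equation}\label{eq:system}
\kappa=\frac{\lambda_0^q}{\gamma_0},\qquad c_n=H_n^a(\lambda_nc_{n+1}),\qquad\lambda_n=\frac{\lambda_{n+1}^q}{m^a}\cdot\frac{\gamma_n}{\gamma_{n+1}}.
\end{equation}
\end{proposition}
\begin{proof}
Since $p\mid q$, we have $\lambda_n^q=\pi^q(1+O(\e))$. Using \eqref{eq:a}, we see that the three right hand sides in \eqref{eq:system} are, respectively,
\[-\frac{\pi^q}{2}(1+O(p^{t+1})),\qquad1+O(m),\qquad\pi(1+O(p^{t+1})).\]
Comparing with \eqref{eq:par}, the system takes the form
\[\theta=pf,\qquad\eta_n=pf_n',\qquad\xi_n=pf_n'',\qquad\text{with }f,f_n',f_n''\in\cA.\]
The assignments of values in $\Z_p$ to all the variables form a complete metric space for the supremum distance. An element of $\cA$ is a uniform limit of polynomials over $\Z_p$, so it is a $1$-Lipschitz function on this space. The system is therefore the fixed point equation of a contraction of ratio $\abs p$, and it has a solution.
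\end{proof}

We fix these values. Now $P\in\Q_p[z]$, the series $g_n$ converge on $\go$, and the $H_n$ map $\go$ into itself. The second and third equations in \eqref{eq:system}, together with \eqref{eq:E}, give
\begin{equation}\label{eq:central}
g_n\big(H_n^a(\lambda_nz)\big)=\frac{\lambda_nm^a(z-c_{n+1})E_{n+1}(z)}{\gamma_n}=\lambda_{n+1}^q\,g_{n+1}(z).
\end{equation}
Define scales and return times by $\sigma_0=\alpha_0=\beta_0=1$ and
\[\sigma_{n+1}=\lambda_n\sigma_n,\qquad\alpha_{n+1}=\alpha_n+a\beta_n,\qquad\beta_{n+1}=\alpha_n+2\beta_n.\]
Note that $\abs{\sigma_n}=\abs\pi^n$.

\begin{proposition}\label{prop:branches}
For all $n\ge0$ and $z\in\go$ the following statements hold:
\begin{enumerate}
\item If $y\in\C_p$ and $y^q=g_n(z)$, then $P^{\alpha_n}(\sigma_{n+1}y)=\sigma_nz$.
\item $P^{\beta_n}(\pm\sigma_nH_n(z))=\sigma_nz$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first equation in \eqref{eq:system} gives $\lambda_0^qg_0(z)=\kappa(z-c_0)E_0(z)$. Since $q$ is even, the case $n=0$ is Lemma~\ref{lem:start}. Assume both statements for $n$.

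If $y^q=g_{n+1}(z)$, then $(\lambda_{n+1}y)^q=g_n(H_n^a(\lambda_nz))$ by \eqref{eq:central}. By (i),
\[P^{\alpha_n}(\sigma_{n+2}y)=\sigma_nH_n^a(\lambda_nz).\]
Applying (ii) $a$ times, we reach $\sigma_n\lambda_nz=\sigma_{n+1}z$. This is (i) for $n+1$.

Similarly, \eqref{eq:H} and (i) give
\[P^{\alpha_n}(\pm\sigma_{n+1}H_{n+1}(z))=-\sigma_nH_n^2(\lambda_nz).\]
Applying (ii) twice, we reach $\sigma_{n+1}z$. This is (ii) for $n+1$.
\end{proof}

\begin{corollary}\label{cor:rep}
Each ball $\sigma_n\go$ contains a repelling periodic point of $P$. In particular, the critical point $0$ belongs to the Julia set.
\end{corollary}
\begin{proof}
The map $H_n$ is a contraction of $\go$, so it has a fixed point $z_n$, and $\abs{H_n'(z_n)}=\abs m$. By Proposition~\ref{prop:branches}(ii), the point $\sigma_nz_n$ is fixed by $P^{\beta_n}$, with multiplier of absolute value $\abs m^{-1}>1$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:D}}

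Let $y_*\in\C_p$ be a root of
\[1-2y^q=\pi^2y.\]
The Newton polygon shows that $\abs{2y_*^q}=1$, so $1\le\abs{y_*}\le\abs p^{-1}$. Consider the balls
\[W=y_*(1+p^2\go)\qquad\text{and}\qquad W_n=\sigma_{n+1}W.\]

\begin{lemma}\label{lem:ball}
We have $P^{\alpha_n}(W_n)\subseteq W_{n+1}$ for all $n\ge0$.
\end{lemma}
\begin{proof}
Let $y\in W$. For $j\ge1$, raising to the $p$-th power maps $1+p^j\go$ into $1+p^{j+1}\go$. Since $p^t$ divides $q$, we get $y^q\in y_*^q(1+p^t\go)$, and so
\[1-2y^q\in\pi^2y_*+p^t\go\subseteq\go.\]
By \eqref{eq:g}, the equation $g_n(z)=y^q$ reads $z=1-2y^q+\e\varphi(z)$ for some $\varphi\in\Z_p\langle z\rangle$. By the contraction principle it has a solution $z\in\go$. Since $p^t=p^2\pi^2$ and $\abs{y_*}\ge1$, this solution satisfies
\[z\in\pi^2y_*+p^t\go\subseteq\pi^2W=\lambda_n\lambda_{n+1}W.\]
By Proposition~\ref{prop:branches}(i), $P^{\alpha_n}(\sigma_{n+1}y)=\sigma_nz\in\sigma_{n+2}W=W_{n+1}$.
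\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:D}]
Put $k_n=\alpha_0+\dots+\alpha_{n-1}$, so that $P^{k_n}(W_0)\subseteq W_n$. All points of $W_n$ have absolute value $r_n=\abs{\pi^{n+1}y_*}$, and $r_n$ decreases to $0$. So no point of the ball $W_0$ escapes to infinity, and $W_0$ lies in the Fatou set. Fix $w\in W_0$ and let $U$ be the Fatou component containing $w$. The sets $P^{k_n}(U)$ are Fatou components different from the basin of $\infty$, so they are open balls not containing $\infty$.

Suppose that $P^{k_n}(U)=P^{k_{n'}}(U)$ for some $n<n'$. This ball contains points of absolute values $r_n>r_{n'}$, so it contains $\{\abs z\le r_n\}$, and hence $\sigma_{n+1}\go$. By Corollary~\ref{cor:rep} it contains a repelling periodic point, which is absurd. Thus $U$ has infinitely many distinct iterates, that is, it is wandering.

Finally, $P^{k_n}(w)\to0$. If $U$ were in the basin of a periodic orbit, that orbit would contain $0$. But a periodic classical critical point lies in the Fatou set, contrary to Corollary~\ref{cor:rep}.
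\end{proof}

\begin{remark}
The same argument shows that the largest ball of the classical Fatou set containing $W_0$ is wandering, so Theorem~\ref{theo:D} also holds for the disk components of~\cite{ben00}. Since $g_n(c_n)=0$, Proposition~\ref{prop:branches}(i) gives $P^{\alpha_n}(0)=\sigma_nc_n\to0$. So $0$ is a recurrent critical point in the Julia set, and its local degree $q$ is divisible by $p$, as the theorem of~\cite{ben00} requires.
\end{remark}

\end{document}
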